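\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\CQ{\mathbb{C}_{\mathbb{Q}}}
\def\Riem{\widehat{\C}}
\def\G{\mathcal{G}_\Delta}
\def\B{\mathcal{B}_\Delta}
\def\X{\overline{X}}
\def\W{\mathcal{W}}
\def\Zt{\widetilde{Z}}
\def\eps{\epsilon}
\def\FE{\mathsf{FreeEnergy}(\lambda,\Delta,\eps)}

\title{A dichotomy for approximating the independent set polynomial\\ in the complex plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For which complex activities $\lambda$ can the independent set polynomial $Z_G(\lambda)$ be approximated on graphs of maximum degree $\Delta$? An FPTAS is known on the zero-free component containing the origin. Hardness is known outside a cardioid, and for a dense set of activities in the closure of the zeros. These results leave open the rest of that closure, including its boundary, and any further zero-free components.

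We classify every activity, for every $\Delta\geq3$, for the problem of approximating $|Z_G(\lambda)|$ within a factor $e^{\eps n}$ on $n$-vertex graphs. There is a compact set $\B$, defined by the boundedness of the tree recursion, such that for $\lambda\in\B$ the problem is solvable in deterministic polynomial time for every $\eps>0$, while for $\lambda\notin\B$ it is NP-hard for some $\eps>0$. If $\lambda\notin\B$ is not a positive real, then constant-factor approximation is \#P-hard. The interior of $\B$ is exactly the complement of the closure of the zeros. For non-real $\lambda$, membership in $\B$ is also equivalent to convergence of the free energy along all locally convergent graph sequences.

The proofs rest on two facts about a fixed non-real activity. The values of the tree recursion are either bounded or dense. When they are bounded, a sparse modification of any graph forces correlation decay.
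\end{abstract}

\section{Introduction}

The independent set polynomial of a graph $G$ is $Z_G(\lambda)=\sum_I\lambda^{|I|}$, summed over the independent sets $I$ of $G$. It is the partition function of the hard-core gas with activity $\lambda$, and its values at negative activities govern the Lov\'asz Local Lemma~\cite{SS}. Fix $\Delta\geq3$, put $d=\Delta-1$, and let $\G$ be the class of graphs of maximum degree at most $\Delta$. We ask for which $\lambda$ one can approximate $Z_G(\lambda)$ on $\G$.

On the real line the answer depends on $\lambda^*=d^d/(d+1)^{d+1}$ and $\lambda_c=d^d/(d-1)^{d+1}$. There is an FPTAS for $-\lambda^*<\lambda<\lambda_c$~\cite{Weitz,HSV,PaR}. For $\lambda>\lambda_c$ and for $\lambda<-\lambda^*$, approximation within some exponential factor is NP-hard~\cite{SlySun,GGS}.

To describe what is known in the plane, let $\mathcal{Z}_\Delta$ be the set of zeros of the polynomials $Z_G$ with $G\in\G$. Let $\CQ$ be the set of complex numbers with rational real and imaginary parts.
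\begin{enumerate}
\item Barvinok's interpolation method~\cite{Bar}, in the form due to Patel and Regts~\cite{PaR}, gives an FPTAS on the component $U_\Delta$ of $\C\setminus\overline{\mathcal{Z}_\Delta}$ that contains $0$.
\item Bez\'akov\'a, Galanis, Goldberg and \v{S}tefankovi\v{c}~\cite{BGGS} proved \#P-hardness for all $\lambda\in\CQ\setminus\R_{\geq0}$ outside the cardioid
\[\Lambda_\Delta=\{z/(1-z)^\Delta:\ |z|\leq1/d\}\]
of Peters and Regts~\cite{PeR}, whose real points form the interval $[-\lambda^*,\lambda_c]$.
\item The cardioid is not the threshold in general, since it can contain zeros in its interior~\cite{Buys,BBP}. De Boer, Buys, Guerini, Peters and Regts~\cite{dB} proved that the \#P-hard activities are dense in $\overline{\mathcal{Z}_\Delta}$. They conjectured that $\C\setminus\overline{\mathcal{Z}_\Delta}$ is connected.
\end{enumerate}
These results do not say which points of $\overline{\mathcal{Z}_\Delta}$ are hard. They also give no algorithm on the boundary of $U_\Delta$, or on any other zero-free component.

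Our main result classifies all activities when the error is measured per vertex, which is the scale of the real hardness results above. The criterion uses the map
\[F(x_1,\dots,x_d)=\frac1{1+\lambda x_1\cdots x_d}.\]
Let $X=X(\lambda)\subset\C$ be the set of numbers obtained from $1$ by repeated applications of $F$ in which the denominator is non-zero. Call $\lambda$ \emph{tame} if $X$ is bounded and $1+\lambda x_1\cdots x_d\neq0$ for all $x_1,\dots,x_d\in X$. Define
\[\B=\{\lambda\in\C:\ \lambda\text{ is tame}\}\setminus(\lambda_c,\infty).\]
We study the following problem.
\begin{description}
\item[\it Name] $\FE$.
\item[\it Instance] An $n$-vertex graph $G\in\G$.
\item[\it Output] A rational $L$ with $\big|L-\log|Z_G(\lambda)|\big|\leq\eps n$. Any output is allowed if $Z_G(\lambda)=0$.
\end{description}

\begin{theorem}\label{thm:main}
Let $\Delta\geq3$ and $\lambda\in\CQ$.
\begin{enumerate}
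\item If $\lambda\in\B$, then for every $\eps>0$ the problem $\FE$ can be solved in deterministic polynomial time.
\item If $\lambda\notin\B$, then $\FE$ is NP-hard for some $\eps>0$. For non-real $\lambda$ this holds even on bipartite graphs.
\end{enumerate}
\end{theorem}

Our second theorem extends the two main theorems of~\cite{BGGS} from the exterior of the cardioid to the whole complement of $\B$.

\begin{theorem}\label{thm:sharpP}
Let $\Delta\geq3$ and $\lambda\in\CQ\setminus(\B\cup\R_{\geq0})$. On bipartite graphs $G\in\G$, it is \#P-hard to approximate $|Z_G(\lambda)|$ within a factor $1.01$, and it is \#P-hard to approximate the argument of $Z_G(\lambda)$ within $\pi/3$. Any output is allowed when $Z_G(\lambda)=0$.
\end{theorem}

The third theorem relates $\B$ to the zeros. With Theorem~\ref{thm:main}, it gives an algorithm on every zero-free component and on the boundary of every such component.

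\begin{theorem}\label{thm:region}
For $\Delta\geq3$, the set $\B$ is a compact subset of $\Lambda_\Delta$ with $\B\cap\R=[-\lambda^*,\lambda_c]$. It contains no point of $\mathcal{Z}_\Delta$, and its interior is $\C\setminus\overline{\mathcal{Z}_\Delta}$.
\end{theorem}

The same set is the threshold for the existence of a thermodynamic limit. A sequence $G_i\in\G$ is \emph{locally convergent} (in the sense of Benjamini and Schramm) if $|V(G_i)|\to\infty$ and, for every $r$, the distribution of the radius-$r$ ball around a uniformly random vertex converges. Earlier convergence results at complex parameters use a zero-free region connected to a trivial point~\cite{CF,Regts}.

\begin{theorem}\label{thm:local}
Let $\Delta\geq3$ and $\lambda\in\C\setminus\R$. Then $\lambda\in\B$ if and only if $\log|Z_{G_i}(\lambda)|/|V(G_i)|$ has a finite limit for every locally convergent sequence $G_i\in\G$.
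\end{theorem}

\subsection{Proof approach}

Boundedness alone cannot give an algorithm, because every $\lambda>\lambda_c$ is tame. What distinguishes a non-real activity is that the closure of $X$ contains a disc. This was discovered in~\cite{BGGS} and used there for hardness. We use it on both sides of the dichotomy.

Suppose first that $\lambda$ is tame. We delete a sparse net of vertices and attach to their neighbours a tree whose value lies inside the disc. Each attached value can then be varied holomorphically while the recursion stays bounded, so Cauchy's estimate bounds the total influence of the attachments. Every long branch of the computation tree passes close to many attachments, and this forces the influence of distant vertices to decay. The argument takes place at the single point $\lambda$ and needs no zero-free path from the origin.

Suppose next that $\lambda$ is not tame. We show that $X$ is dense at this same activity. The argument of~\cite{dB} obtains density at nearby activities. In the limit $\Delta\to\infty$, Bencs, Buys and Peters~\cite{BBP} proved the analogous alternative, and the closedness of the analogue of $\B$, using a convexity that is not available at finite degree. We instead add up many small perturbations along a binary subtree. Density then gives gadgets whose size is linear in the number of bits of precision, and linear size is what yields an exponential gap.

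\subsection{What remains open}

Theorem~\ref{thm:main} is a complete classification at the exponential scale, but its algorithm is not an FPTAS. We do not decide whether an FPTAS exists on $\B\setminus U_\Delta$, and we do not settle the connectedness conjecture of~\cite{dB}. If that conjecture holds, our results classify constant-factor approximation everywhere off the boundary of $\B$.

\section{Proof Outline}\label{sec:outline}

We write $Z_G$ for $Z_G(\lambda)$, $D(c,r)$ for an open disc, and $\X$ for the closure of $X$ in the Riemann sphere $\Riem$. Implicit constants depend only on $\Delta$ and $\lambda$. In a \emph{rooted tree}, every vertex has at most $d$ children. The \emph{value} of a rooted tree $T$ with root $r$ is $x(T)=Z_{T-r}/Z_T$, and the empty tree has value $1$.

\subsection{Bounded or dense}

For $\lambda\notin\R$, let $\omega$ be the fixpoint of $f(x)=F(x,\dots,x)$ of smallest modulus. For $\lambda\in\CQ$ the following statement is contained in \cite[Proposition~10]{BGGS}.\footnote{Numbering in~\cite{BGGS} refers to the arXiv version of July 2020.} We need it for all non-real $\lambda$, so we give a short version of their argument.

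\begin{proposition}\label{prop:disc}
If $\lambda\notin\R$, then $\X$ contains a disc centred at $\omega$.
\end{proposition}

The main step on the hardness side is the following.

\begin{proposition}\label{prop:dense}
If $\lambda\notin\R$ is not tame, then $\X=\Riem$.
\end{proposition}

\subsection{Gadgets of linear size}

Density can be made efficient, and it is stable under perturbation of the activity. It was shown in~\cite{dB} that density gives gadgets of polynomial size.

\begin{proposition}\label{prop:gadget}
Let $\lambda_0\notin\R$ and suppose that $X(\lambda_0)$ is dense. There are a neighbourhood $\mathcal{N}$ of $\lambda_0$ and constants $C>0$ and $\theta<1$ with the following property. For all $\lambda\in\mathcal{N}$, $|\mu|\leq\max\{3,|\lambda|\}$ and $k\geq1$, there is a rooted tree $T$ with between $k$ and $Ck$ vertices such that
\[Z_T\neq0\qquad\text{and}\qquad|\lambda x(T)-\mu|\leq C\theta^k.\]
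For fixed $\lambda\in\mathcal{N}\cap\CQ$ and input $\mu\in\CQ$, the tree can be found in time polynomial in $k$ and the bit size of $\mu$.
\end{proposition}

\subsection{Marks force correlation decay}

Let $\lambda\notin\R$ be tame. By Proposition~\ref{prop:disc}, we can fix a non-empty rooted tree $T_0$ whose value $w$ is the centre of a closed disc of radius $\rho>0$ contained in $\X$.

A \emph{marked graph} is a graph $H\in\G$ in which some vertices of degree at most $d$ are marked. Induced subgraphs inherit the marks. Let $\Zt_H$ be the partition function in which marked vertices have activity $\lambda w$ and all other vertices have activity $\lambda$. We call $H$ \emph{$R$-covered} if every vertex is within distance $R$ of a marked vertex.

\begin{proposition}\label{prop:decay}
Let $\lambda\notin\R$ be tame and let $R\geq1$ be an integer. For every $R$-covered marked graph $H$ with ordered vertices and every vertex $v$, the ball of radius $e^{O(R)}$ around $v$ determines $\log|\Zt_H/\Zt_{H-v}|$ up to an additive error $1/R$. For $\lambda\in\CQ$, the approximation can be computed in time $\exp(e^{O(R)})$.
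\end{proposition}

\subsection{Dependencies between results}

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Result & Proved in & Depends on\\
\hline
Proposition~\ref{prop:disc} & Section~\ref{sec:region} & Lemma~\ref{lem:cover}\\
Theorem~\ref{thm:region} & Section~\ref{sec:region} & Propositions~\ref{prop:disc}--\ref{prop:gadget}, Lemma~\ref{lem:tame}\\
Proposition~\ref{prop:gadget} & Section~\ref{sec:gadget} & Lemma~\ref{lem:cover}\\
Theorems~\ref{thm:main}(2) and~\ref{thm:sharpP} & Section~\ref{sec:hard} & Propositions~\ref{prop:dense} and~\ref{prop:gadget}\\
Proposition~\ref{prop:decay} & Section~\ref{sec:alg} & Proposition~\ref{prop:disc}, Lemmas~\ref{lem:tame} and~\ref{lem:delete}\\
Theorems~\ref{thm:main}(1) and~\ref{thm:local} & Section~\ref{sec:alg} & Propositions~\ref{prop:dense}--\ref{prop:decay}, Lemmas~\ref{lem:tame} and~\ref{lem:delete}\\
Proposition~\ref{prop:dense} & Section~\ref{sec:dense} & Proposition~\ref{prop:disc}\\
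\hline
\end{tabular}
\end{center}

\section{Preliminaries}

\subsection{Trees and ratios}

Suppose that the root of $T$ has subtrees $T_1,\dots,T_d$, some possibly empty, with $Z_{T_i}\neq0$. Then $Z_T=\big(1+\lambda\prod_ix(T_i)\big)\prod_iZ_{T_i}$. Hence $X$ is the set of values of those rooted trees in which the subtree below every vertex has a non-zero partition function. In particular $0\notin X$.

Let $v$ be a vertex of a graph $H$, with neighbours $u_1<\dots<u_k$, and put $H_i=H-\{v,u_1,\dots,u_{i-1}\}$. Whenever the denominators are non-zero, telescoping gives
\begin{equation}\label{eq:rec}
\frac{Z_H}{Z_{H-v}}=1+\lambda\prod_{i=1}^k\frac{Z_{H_i-u_i}}{Z_{H_i}}.
\end{equation}
The \emph{computation tree} of $(H,v)$ has root $(H,v)$, and the subtrees of the root are the computation trees of the pairs $(H_i,u_i)$. This is the tree of self-avoiding walks~\cite{SS,Weitz}, in the form used in~\cite{Bencs}. Its maximum degree is at most that of $H$.

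\subsection{Tame activities}

Let $\lambda\neq0$ be tame. Then $|1+\lambda x_1\cdots x_d|$ is bounded above and bounded away from $0$ on $X^d$. So $F$ has no pole on $\X^d$ and maps it into $\X$, and there is a constant $K\geq2$ such that
\begin{equation}\label{eq:K}
1/K\leq|x|\leq K\ \text{ on }\X,\qquad 1/K\leq|1-x|\leq K\ \text{ on }F(\X^d).
\end{equation}

\begin{lemma}\label{lem:tame}
Let $\lambda$ be tame and $H\in\G$. Then $Z_H\neq0$, and $Z_{H-v}/Z_H\in X$ for every vertex $v$ of degree at most $d$.
\end{lemma}
\begin{proof}
We use induction on the number of vertices, first for forests and then for all graphs. The ratios on the right of~\eqref{eq:rec} lie in $X$, because $u_i$ has degree at most $d$ in $H_i$. If $v$ has degree at most $d$, the right side is therefore the reciprocal of an element of $X$. This settles forests, since a non-empty forest has such a vertex. If $v$ has degree $\Delta$, the right side equals $Z_T/Z_{T-r}$ for a tree $T\in\G$, so it is non-zero by the case of forests.
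\end{proof}

Thus deleting a vertex of degree less than $\Delta$ changes $\log|Z_H|$ by at most $\log K$. Vertices of degree $\Delta$ need more care. Call a ball in $H$ \emph{full} if it induces a tree and all its vertices have degree $\Delta$ in $H$. A full ball of radius $m$ has at least $2^m$ vertices.

\begin{lemma}\label{lem:delete}
Let $\lambda\neq0$ be tame and $H\in\G$. If the ball of radius $m$ around $v$ is not full, then $\log|Z_H/Z_{H-v}|=O(m+1)$.
\end{lemma}
\begin{proof}
The upper bound follows from~\eqref{eq:rec}. For the lower bound, let $T$ be the computation tree of $(H,v)$ and $r$ its root, so that $Z_H/Z_{H-v}=Z_T/Z_{T-r}$.

There is a path from $v$ in $H$, with at most $2m$ edges, whose last vertex either has degree less than $\Delta$ or is adjacent to a vertex of the path other than its predecessor. Follow this path in $T$. Either we reach its end, or we are stopped because the next vertex has already been deleted. In both cases we arrive at a node of degree less than $\Delta$ in $T$.

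Let $\pi$ be the path in $T$ from $r$ to this node. Delete the nodes of $\pi$ from $T$, from the bottom up. Each has degree less than $\Delta$ when it is deleted, so $|Z_T|\geq K^{-2m-1}|Z_{T-\pi}|$. Deleting them from $T-r$, from the top down, gives $|Z_{T-r}|\leq K^{2m}|Z_{T-\pi}|$.
\end{proof}

\subsection{Contracting maps that cover}

The next lemma is a perturbation-stable form of the method of \cite[Lemma~12]{BGGS}.

\begin{lemma}\label{lem:cover}
Let $0<|a|<1$. Let $\mathcal{P}\subset\C$ be a finite set such that every point of modulus at most $1/|a|$ is within distance $1/2$ of $\mathcal{P}$. There are $\delta>0$ and $\theta<1$ with the following property. Suppose that, for each $p\in\mathcal{P}$, the map $\Phi_p$ is holomorphic on $D(0,5)$ and satisfies $|\Phi_p(s)-a(s+p)|\leq\delta$ there. Then for all $s,s_0$ in the closed unit disc and all $k\geq1$, there are $p_1,\dots,p_k\in\mathcal{P}$ such that
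\[|\Phi_{p_1}\circ\dots\circ\Phi_{p_k}(s_0)-s|\leq2\theta^k,\]
and all intermediate points have modulus at most $3$.
\end{lemma}
\begin{proof}
Take $\delta<\min\{|a|/2,1-|a|\}$. By Cauchy's estimate, $|\Phi_p'|\leq\theta:=|a|+\delta$ on the closed disc of radius $3$. Given $|s|\leq1$, choose $p_1$ with $|s/a-p_1|\leq1/2$. By Rouch\'e's theorem, $s$ has a preimage under $\Phi_{p_1}$ in the unit disc. Repeating this $k$ times gives $p_1,\dots,p_k$ and a backward orbit of $s$ in the unit disc. The point $s_0$ is within distance $2$ of the end of this orbit, and each forward step multiplies the distance by at most $\theta$.
\end{proof}

\section{Proving the properties of the region}\label{sec:region}

\begin{proof}[Proof of Proposition~\ref{prop:disc}]
Put $a=\omega-1$. We use three facts from \cite[Lemmas~11, 41 and~42]{BGGS}, which hold for every non-real $\lambda$.
\begin{itemize}
\item There is a sequence $h_k\to0$ with $h_k\neq0$ and $\omega+h_k\in X$.
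\item The number $a$ is non-real, and $0<|a|<1$.
\item The values at $a$ of polynomials with non-negative integer coefficients are dense in $\C$.
\end{itemize}
Each partial derivative of $F$ at $(\omega,\dots,\omega)$ equals $-\lambda\omega^{d+1}=a$.

Let $A$ be the set of $y\in\C$ for which $\X$ contains a sequence of the form $\omega+h_k(y+o(1))$. Then $0,1\in A$. Applying $F$ shows that $a(y+y')\in A$ whenever $y,y'\in A$. So the set of $y$ such that $a^ny\in A$ for all large $n$ contains $0$ and $1$, and is closed under addition and under multiplication by $a$. By the third fact it is dense.

Choose within it a set $\mathcal{P}$ as in Lemma~\ref{lem:cover}, and an $n$ with $a^n\mathcal{P}\subset A$. Put $h=a^nh_k$. For $p\in\mathcal{P}$ there are points $y_p=\omega+h(p+o(1))$ in $\X$. As $k\to\infty$, the maps
\[\Phi_p(s)=\big(F(\omega+hs,y_p,\omega,\dots,\omega)-\omega\big)/h\]
converge to $a(s+p)$ uniformly on $D(0,5)$. They send points $s\in D(0,5)$ with $\omega+hs\in\X$ to points with the same property. For large $k$, Lemma~\ref{lem:cover} with $s_0=0$ gives $D(\omega,|h|)\subset\X$.
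\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:region}]
For $\lambda\geq0$ we have $X\subset(0,1]$, and for $-\lambda^*\leq\lambda<0$ induction gives $X\subset[1,\Delta/d]$. These activities are tame. For $\lambda<-\lambda^*$, \cite[Lemma~4]{GGS} gives graphs in $\G$ with a vertex $v$ of degree one for which $(Z_G-Z_{G-v})/Z_{G-v}$ is arbitrarily close to any given real number. If $\lambda$ were tame, this ratio would lie in the bounded set $\lambda X$. Hence $\B\cap\R=[-\lambda^*,\lambda_c]$.

Let $\lambda\notin\R$ be tame. The iterates of $f$ are uniformly bounded on the disc of Proposition~\ref{prop:disc}, so Cauchy's estimate gives $d|1-\omega|=|f'(\omega)|\leq1$. Since $\lambda=z/(1-z)^\Delta$ for $z=1-\omega$, we conclude that $\B\subset\Lambda_\Delta$.

Any $\lambda_0\in\Lambda_\Delta\setminus\B$ is non-real. By Propositions~\ref{prop:dense} and~\ref{prop:gadget}, for every $\lambda$ near $\lambda_0$ there are rooted trees with $1+\lambda x(T)$ arbitrarily small. Such a $\lambda$ is not tame. As $\Lambda_\Delta$ is compact, so is $\B$.

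By Lemma~\ref{lem:tame}, $\B$ is disjoint from $\mathcal{Z}_\Delta$, so its interior is disjoint from $\overline{\mathcal{Z}_\Delta}$. For the converse we use the main theorem of~\cite{dB}. It states that $\overline{\mathcal{Z}_\Delta}$ is the closure of the set of activities at which the ratios $(Z_G-Z_{G-v})/Z_{G-v}$, for $G\in\G$ and $\deg v\leq1$, are dense. These ratios include $\lambda X$. By Proposition~\ref{prop:dense}, every non-real point of the open set $\C\setminus\overline{\mathcal{Z}_\Delta}$ therefore lies in $\B$. Since $\B$ is closed, the whole open set lies in $\B$.
\end{proof}

\section{Implementing activities with gadgets of linear size}\label{sec:gadget}

For $\mu\neq0$, let $g_\mu(x)=1/(1+\mu x)$. This M\"obius map sends $\infty$ to $0$ and $0$ to $1$.

\begin{proof}[Proof of Proposition~\ref{prop:gadget}]
The compositions $g_{\mu_1}g_{\mu_2}g_{\mu_3}$ are dense in the M\"obius group. Indeed, given a generic M\"obius map $\Phi$, choose $\mu_1$ so that $g_{\mu_1}(1)=\Phi(\infty)$, and then $\mu_2$ so that $g_{\mu_1}g_{\mu_2}(1)=\Phi(0)$. The map $(g_{\mu_1}g_{\mu_2}g_1)^{-1}\Phi$ fixes $0$ and $\infty$, so it is multiplication by some $\mu_3$. Then $\Phi=g_{\mu_1}g_{\mu_2}g_{\mu_3}$.

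Fix a rational $\sigma$ with $\sigma|\lambda_0|>\max\{3,|\lambda_0|\}$, and use the coordinate $s=x/\sigma$. Take $a=1/2$ and $\mathcal{P},\delta,\theta$ as in Lemma~\ref{lem:cover}. Since $X(\lambda_0)$ is dense, for each $p\in\mathcal{P}$ there are rooted trees $Y_1,Y_2,Y_3$ with the following properties at $\lambda=\lambda_0$. Their partition functions and values are non-zero, and
\[\Phi_p=g_{\lambda x(Y_1)}\,g_{\lambda x(Y_2)}\,g_{\lambda x(Y_3)}\]
is within $\delta/2$ of $(s+p)/2$ on $D(0,5)$ in the coordinate $s$. Only finitely many trees are involved. So the hypothesis of Lemma~\ref{lem:cover} holds for all $\lambda$ in a neighbourhood $\mathcal{N}$ of $\lambda_0$, on which we may also assume $\sigma|\lambda|>\max\{3,|\lambda|\}$. The lemma gives a word of $3k$ maps $g_{\lambda x(Y)}$ that sends $1$ to within $2\sigma\theta^k$ of $\mu/\lambda$.

To realise the word, start with the empty tree. For each map $g_{\lambda x(Y)}$, create a new root whose subtrees are the current tree $T$ and a copy of $Y$. This replaces the pair $(Z_{T-r},Z_T)$ by
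\[Z_Y\cdot\big(Z_T,\ Z_T+\lambda x(Y)Z_{T-r}\big).\]
The transformation is linear and invertible, so the pair never becomes $(0,0)$. The final ratio is finite, and hence the final tree has $Z_T\neq0$.

For $\lambda,\mu\in\CQ$, the backward orbit in Lemma~\ref{lem:cover} can be computed exactly. At each step we try every $p$, and the bit size grows by $O(1)$.
\end{proof}

\section{Hardness}\label{sec:hard}

Joining a vertex to the root of a tree $T$ with $Z_T\neq0$ has the effect of changing its activity to $\lambda x(T)$ and multiplying the partition function by $Z_T$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
The real cases are the results of~\cite{SlySun,GGS} quoted in the introduction. Let $\lambda\notin\R$. By Proposition~\ref{prop:dense} we may use Proposition~\ref{prop:gadget}.

Alimonti and Kann~\cite{AK} showed that maximum independent set is APX-hard on cubic graphs. So, for some $\gamma>0$, it is NP-hard to approximate the independence number $\alpha(H)$ of an $n$-vertex cubic graph $H$ within $\gamma n$. Let $n$ be large, choose $s$ with $\lambda s^3=n$, and put $\mu_0=1/s-2$. In polynomial time we can construct trees $T_1,T_2$ with $O(\log n)$ vertices such that
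\[\mu:=\lambda x(T_1)=\mu_0+O(n^{-4}),\qquad \nu:=\lambda x(T_2)=-1+O(n^{-4}).\]
Replace each edge $uv$ of $H$ by a path $u,a,b,a',v$. Join copies of $T_1$ to $a$ and $a'$, and a copy of $T_2$ to $b$. The resulting graph $G$ is bipartite, belongs to $\G$, and has $O(n\log n)$ vertices.

Apart from the factor $Z_{T_1}^2Z_{T_2}$, the path contributes $M_j$ when $j$ of its two ends are occupied, where
\[M_0=1+2\mu+\nu+\mu^2,\qquad M_1=1+\mu+\nu,\qquad M_2=1+\nu.\]
Thus $M_0=\mu_0/s+O(n^{-4})$, $M_1=\mu_0+O(n^{-4})$ and $M_2=O(n^{-4})$. Writing $e(S)$ for the number of edges of $H$ inside $S$, we get
\[Z_G=\big(Z_{T_1}^2Z_{T_2}M_0\big)^{3n/2}\sum_{S\subseteq V(H)}\Lambda^{|S|}\beta^{e(S)},\]
where $\Lambda=\lambda(M_1/M_0)^3=n(1+O(n^{-3}))$ and $\beta=M_0M_2/M_1^2=O(n^{-4})$.

The independent sets $S$ contribute $(1+o(1))Z_H(n)$ to the sum. A set with $e(S)=k\geq1$ is the union of an independent set and at most $k$ further vertices. So the other sets contribute at most
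\[(1+o(1))Z_H(n)\sum_{k\geq1}\big((n+1)n|\beta|\big)^k=o(Z_H(n))\]
in absolute value. The prefactor is non-zero and can be computed exactly. Since $n^{\alpha(H)}\leq Z_H(n)\leq2^nn^{\alpha(H)}$, we have $Z_G\neq0$ and
\[\log|Z_G|=\tfrac{3n}2\log|Z_{T_1}^2Z_{T_2}M_0|+\alpha(H)\log n+O(n).\]
A solution of $\FE$ on $G$ therefore gives $\alpha(H)$ within $O(\eps n)+o(n)$. This is less than $\gamma n$ when $\eps$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharpP}]
The case $\lambda<-\lambda^*$ is in~\cite{BGGS}. For non-real $\lambda$, the reductions in \cite[Section~6]{BGGS} use the hypothesis $\lambda\notin\Lambda_\Delta$ only through their Proposition~6. That proposition supplies a polynomial-time algorithm which takes $\lambda'\in\CQ$ and a rational $\eta>0$, both in binary. It returns a bipartite graph $G\in\G$ and a vertex $v$ of degree one such that
\[Z_{G-v}\neq0\qquad\text{and}\qquad\big|(Z_G-Z_{G-v})/Z_{G-v}-\lambda'\big|\leq\eta,\]
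together with the values $Z_G$ and $Z_{G-v}$. It suffices to give such an algorithm for $\lambda\notin\B$.

We find a rooted tree $T$ with $Z_T\neq0$ and $|\lambda x(T)-\lambda'|\leq\eta$, and join a new vertex $v$ to its root. Partition functions of trees are computable exactly in polynomial time. If $|\lambda'|\leq|\lambda|$, Propositions~\ref{prop:dense} and~\ref{prop:gadget} give $T$ directly. Otherwise $\mu=\lambda/\lambda'-1$ has modulus at most $2$, and they give a tree $T'$ with
\[|\lambda x(T')-\mu|\leq\frac{|\lambda|}{2|\lambda'|}\min\Big\{1,\frac{\eta}{|\lambda'|}\Big\}.\]
Placing a new root above $T'$ gives a tree $T$ with $\lambda x(T)=\lambda/(1+\lambda x(T'))$, which is within $\eta$ of $\lambda'$.
\end{proof}

\section{The algorithm}\label{sec:alg}

\subsection{Proof of Proposition~\ref{prop:decay}}

Let $H^+\in\G$ be obtained from $H$ by joining a copy of $T_0$ to every marked vertex. Then $\Zt_H/\Zt_{H-v}=Z_{H^+}/Z_{H^+-v}$. There is a leaf of $H^+$ within distance $R+|V(T_0)|$ of $v$, so Lemma~\ref{lem:delete} gives
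\begin{equation}\label{eq:lower}
|\Zt_H/\Zt_{H-v}|\geq e^{-O(R)}.
\end{equation}

Form the computation tree of $(H,v)$, and add a \emph{special leaf} of value $w$ as a child of each node whose vertex is marked. Every non-root node has at most $d$ children. Each non-root node $u$ that is not special gets the value $x_u\in X$ obtained by applying $F$ to the values of its children, padded with ones. By~\eqref{eq:rec},
\begin{equation}\label{eq:root}
\Zt_H/\Zt_{H-v}=1+\lambda\prod_cx_c,
\end{equation}
where $c$ ranges over the children of the root. We approximate $x_c$ for each child $c$ that is not special.

\paragraph{Every branch has many good nodes.}
Call a node \emph{good} if there is a special leaf at most $R+2$ levels below it. Put $Q=\Delta^{R+2}$. We claim that every downward path $(H_0,v_0),\dots,(H_{\ell-1},v_{\ell-1})$ from the root contains at least $\ell/Q$ good nodes.

Fix $j$, and take a path $\gamma$ in $H$ of length at most $R$ from $v_j$ to a marked vertex. Let $i\leq j$ be least such that $v_i$ lies on $\gamma$ or has a neighbour on $\gamma$. All vertices missing from $H_i$ lie in the closed neighbourhoods of $v_0,\dots,v_{i-1}$, so $\gamma$ is contained in $H_i$. Hence $v_i$ is within distance $R+1$ of a marked vertex in $H_i$. A shortest path to that vertex is induced, so none of its later vertices is deleted as we follow it down the computation tree. Thus $(H_i,v_i)$ is good. Finally, $v_j$ is within distance $R+1$ of $v_i$ in $H$, so each $i$ arises from at most $Q$ indices $j$. This proves the claim.

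\paragraph{Truncation.}
Fix $k\geq1$. For $1\leq j\leq k$, let $A_j$ be the set of nodes that are the $j$-th good node on their path from $c$. The \emph{frontier} consists of the non-special nodes that lie exactly $R+2$ levels below a node of $A_k$. Remove all nodes strictly below the frontier. By the claim, the remaining tree has depth $O(Qk)$.

Every $u\in A_j$ still has a special leaf at most $R+2$ levels below it. Indeed, on any path through $u$ the $k$-th good node, if there is one, is at or below $u$. So the frontier is at least $R+2$ levels below $u$.

Assign arbitrary values in $\X$ to the frontier, and compute upwards with $F$. All resulting values lie in $\X$. For a node $u$ at or below a node $a$, put
\[J(a,u)=\left|\frac{\partial\log x_a}{\partial\log x_u}\right|=\prod_b|1-x_b|,\]
where $b$ ranges over the path from $a$ to $u$, excluding $u$. By~\eqref{eq:K}, each factor lies in $[1/K,K]$.

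\paragraph{The frontier has small total influence.}
Give each special leaf $s$ below $a$ the value $w+\rho t e^{\mathrm{i}\phi_s}$, where $|t|\leq1$. Then $x_a$ is a holomorphic function of $t$, bounded by $K$. Choose the phases $\phi_s$ so that the terms of its derivative at $t=0$ are aligned. Cauchy's estimate gives
\[\sum_sJ(a,s)\leq K^3/\rho.\]
(Deriving an influence bound from multivariate analyticity in this way is familiar from work on spectral independence, for example~\cite{CLV}.) Each special leaf serves at most $R+2$ good nodes. Summing over nodes at or below $a$, we obtain
\begin{equation}\label{eq:budget}
\sum_{j=1}^k\sum_{u\in A_j}J(a,u)\leq L:=(R+2)K^{R+5}/\rho.
\end{equation}
Let $I_j=\sum_{u\in A_j}J(c,u)$. Applying~\eqref{eq:budget} at each $a\in A_j$ gives $I_k\leq LI_j$. Applying it at $c$ gives $\sum_jI_j\leq L$. Hence $I_k\leq L^2/k$, and for every assignment to the frontier,
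\begin{equation}\label{eq:frontier}
\sum_{u\text{ in the frontier}}J(c,u)\leq I^*:=(dK)^{R+2}L^2/k=e^{O(R)}/k.
\end{equation}

\paragraph{From derivatives to differences.}
The set $\X$ need not be connected, so we interpolate randomly. Give each frontier node the value $1$ with probability $t$ and its true value with probability $1-t$, independently. Let $E(t)$ be the expected value of $x_c$.

When the other frontier values are fixed, $x_c$ is a M\"obius function $\varphi$ of $x_u$. Every M\"obius map satisfies
\[(\varphi(y)-\varphi(y'))^2=\varphi'(y)\varphi'(y')(y-y')^2.\]
Let $J_u^+$ and $J_u^-$ be the values of $J(c,u)$ when $x_u$ is $1$ and when it has its true value. By~\eqref{eq:K}, switching $u$ changes $x_c$ by at most
\[2K^3\sqrt{J_u^+J_u^-}\leq K^3\,\frac{tJ_u^++(1-t)J_u^-}{\sqrt{t(1-t)}}.\]
The derivative $E'(t)$ is the sum over $u$ of the expected changes, and the expectation of the numerator is the expectation of $J(c,u)$. So~\eqref{eq:frontier} gives $|E'(t)|\leq K^3I^*/\sqrt{t(1-t)}$. Integrating,
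\[|E(1)-E(0)|\leq\pi K^3I^*=e^{O(R)}/k.\]

Here $E(0)$ is the true value of $x_c$, and $E(1)$ is computed from the truncated tree. By~\eqref{eq:lower} and~\eqref{eq:root}, a suitable $k=e^{O(R)}$ gives $\Zt_H/\Zt_{H-v}$ with relative error at most $1/(4R)$. The truncated tree has depth $e^{O(R)}$, and good nodes are recognised by looking $R+2$ levels further down. This proves the proposition.\qed

\subsection{Proof of Theorem~\ref{thm:main}(1)}

Suppose first that $\lambda\in[-\lambda^*,\lambda_c]$. For every vertex $v$ we have $|1-Z_{G-v}/Z_G|\leq1$. This is clear for $\lambda\geq0$. For $\lambda<0$ it holds because $X\subset[1,\Delta/d]$, so the right side of~\eqref{eq:rec} lies in $[1-1/d,1]$. Since
\[\lambda\,\frac{\mathrm{d}}{\mathrm{d}\lambda}\log Z_G=\sum_v(1-Z_{G-v}/Z_G),\]
it suffices to run the known FPTAS at a fixed activity $\lambda'\in(-\lambda^*,\lambda_c)$ close to $\lambda$.

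Now let $\lambda\notin\R$ be tame, and fix an integer $R\geq6$. Components with at most $R$ vertices are evaluated by brute force, so assume that $G$ is connected and $n>R$. Choose greedily a maximal set $N$ of vertices with pairwise distances greater than $R$. Let $H$ be $G-N$ with all former neighbours of $N$ marked. Then $H$ is $R$-covered. We claim that
\begin{equation}\label{eq:net}
\log|Z_G|-\log|\Zt_H|=O\big(n(\log R)/R\big).
\end{equation}

The balls of radius $\lfloor R/2\rfloor$ in $G$ around the vertices of $N$ are disjoint, and each has more than $R/2$ vertices. So $|N|\leq2n/R$. Attaching the copies of $T_0$ one leaf at a time shows that $\log|\Zt_H|-\log|Z_{G-N}|=O(n/R)$.

Since $G$ is connected, we can order $N$ as $u_1,u_2,\dots$ so that each $u_i$ with $i\geq2$ is within distance $2R+1$ of an earlier one. Let $b_i$ be the size of the ball around $u_i$ considered above. Let $m_i$ be the least radius for which the ball around $u_i$ in $G-\{u_1,\dots,u_{i-1}\}$ is not full. Then $m_1\leq1+\log_2n$. For $i\geq2$ we have
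\[m_i\leq2R\qquad\text{and}\qquad b_i\geq2^{\min\{m_i-1,\lfloor R/2\rfloor\}},\]
so $m_i=O(\log b_i)$. By Lemma~\ref{lem:delete}, deleting $N$ in this order changes $\log|Z_G|$ by $O(\log n+\sum_i\log b_i)$. This is $O(n(\log R)/R)$, because $n>R$, $b_i>R/2$ and $\sum_ib_i\leq n$. We have proved~\eqref{eq:net}.

Finally, delete the vertices of $H$ one at a time, in non-increasing order of their distance from the marked set. Every remaining vertex keeps its shortest path to a mark, so all intermediate graphs are $R$-covered. This writes $\log|\Zt_H|$ as a telescoping sum of at most $n$ terms, and Proposition~\ref{prop:decay} approximates each of them within $1/R$. The total error is $O(n(\log R)/R)$, which is at most $\eps n$ for a suitable constant $R$. The algorithm performs $O(n)$ local computations of constant size.\qed

\subsection{Proof of Theorem~\ref{thm:local}}

Let $\lambda\in\B\setminus\R$ and fix $R$. Give the vertices independent uniform labels in $[0,1]$. Form the estimate of the previous section, using the labels to order the vertices, to choose $N$ greedily, and to break ties. Share the contribution of each small component equally among its vertices. The estimate is then a sum of one bounded term for each vertex. Each term is determined by a labelled ball of bounded radius and the trace of $N$ on that ball.

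The greedy rule is local, by the argument of Nguyen and Onak~\cite{NO}. Whether $v\in N$ is determined within distance $jR$ of $v$, unless there is a sequence of $j+1$ vertices starting at $v$ with decreasing labels and consecutive distances at most $R$. Such a sequence exists with probability at most $\Delta^{(R+1)j}/(j+1)!$, which tends to $0$.

Hence the expected term of $v$ is a uniform limit of functions of balls around $v$. Its average over $v$ therefore converges along every locally convergent sequence. This average is within $O((\log R)/R)$ of $\log|Z_{G_i}|/|V(G_i)|$. Letting $R\to\infty$ shows that the latter converges.

Conversely, let $\lambda\notin\B\cup\R$. Propositions~\ref{prop:dense} and~\ref{prop:gadget} give trees $T_k$ with between $k$ and $Ck$ vertices such that $|1+\lambda x(T_k)|\leq C\theta^k$. Let $T_k'$ be $T_k$ with a new root placed above it, so that $|Z_{T_k'}|\leq C\theta^k|Z_{T_k}|$. Pass to a locally convergent subsequence of $(T_k)$, and interleave it with the corresponding trees $T_k'$. The new sequence is locally convergent, but its normalised logarithms have no finite limit.\qed

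\section{Proof of Proposition~\ref{prop:dense}}\label{sec:dense}

Let $\lambda\notin\R$ be non-tame. Let $V$ be the closure of the interior of $\X$, which is non-empty by Proposition~\ref{prop:disc}. Let $\Gamma$ be the set of M\"obius maps that send $V$ into itself. This is a closed semigroup, and it contains the inverse of each of its elements of finite order.

For $y\in X$, the map $g_{\lambda y}$ sends $X$, with at most one point removed, into $X$. It therefore preserves the interior of $\X$. Hence $g_{\lambda y}\in\Gamma$ for every $y\in\X\setminus\{0,\infty\}$. We will show that $V=\Riem$.

\subsection{The case of an exact zero}

Suppose that $1+\lambda x_1\cdots x_d=0$ for some $x_i\in X$. Then $Z_T=0$ for some tree $T\in\G$. Take a smallest such tree and remove a leaf. What remains, rooted at the neighbour of that leaf, has a value $y\in X$ with $1+\lambda y=0$. So $\Gamma$ contains $g_{-1}$, which has order three and permutes $0,1,\infty$ cyclically. Consequently $\Gamma$ contains
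\[g_{-1}^{-1}g_{\lambda y}:\ x\mapsto-\lambda yx\qquad\text{for all }y\in\X\setminus\{0,\infty\}.\]

Choose $y_0\neq0$ and $r>0$ such that $|\lambda y_0|\neq1$ and $y_0e^s\in V$ for all $|s|<r$. Then $V$ contains $y_0(-\lambda y_0)^ne^s$ for all $n\geq1$ and $|s|<nr$. These points fill a punctured neighbourhood of $0$ or of $\infty$. Applying powers of $g_{-1}$ shows that $V$ contains neighbourhoods of both. Iterating $x\mapsto-\lambda y_0x$ on one of them gives $V=\Riem$.

\subsection{Discs at every scale}

From now on, suppose that no denominator vanishes and that $X$ is unbounded. By continuity, $g_\mu(\X)\subset\X$ whenever $\mu$ is $\lambda$ times a product of $d-1$ elements of $\X\setminus\{0,\infty\}$. Put
\[S=\{z\in\Riem:\ 1/(1+z)\in\X\}.\]

\begin{lemma}\label{lem:scales}
There is $c_0>0$ such that, for every $\ell>0$, the set $S\cap D(0,\ell)$ contains a disc of radius $c_0\ell$.
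\end{lemma}
\begin{proof}
Take $\mu_k\in\lambda X$ with $\mu_k\to\infty$ and $\mu_k/|\mu_k|\to e^{\mathrm{i}\psi}$. The maps $g_{\mu_k}g_{\mu_k}$ converge to $x\mapsto x/(1+x)$, so this map preserves $\X$. Hence $1/n\in\X$ for all $n\geq1$. For $t>0$ and $n_k=\lceil|\mu_k|/t\rceil$, we have $g_{\mu_k}(1/n_k)\to1/(1+te^{\mathrm{i}\psi})$. So $\X$ contains an arc from $1$ to $0$.

Let $Y$ be the connected component of $\X$ containing this arc, and let $\mu$ be $\lambda$ times a product of $d-1$ elements of $X$. The set $g_\mu(Y)\subset\X$ is connected and contains $g_\mu(0)=1$, so it lies in $Y$. Every element of $X$ is obtained from $1$ by such maps, so $Y=\X$.

Thus $\X$ is connected and contains $0$ and $\infty$, so it contains a point $x$ of any given positive modulus. If $D\subset\X\setminus\{0,\infty\}$ is a fixed disc, then $\lambda xD\subset S$. The lemma follows.
\end{proof}

\subsection{Large values come with large discs}

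\begin{lemma}\label{lem:fat}
There is $c>0$ such that, for every $x\in X$ with $|x|\geq5$, the set $\X$ contains a disc $D(y,c|y|)$ with $|y|\geq c|x|$.
\end{lemma}
\begin{proof}
Take a rooted tree with root $r$ and value $x$. Add empty children so that every original vertex has $d$ children, and designate two of them. Let $x_v$ be the value of the subtree at $v$, and put $z_v=1/x_v-1$. Thus $z_v=\lambda\prod_ux_u$, over the children $u$, at an original vertex, and $z_v=0$ at an empty one.

We explore a binary subtree $\mathcal{R}$ from the root. Set $b_r=x_r$ and $\kappa_r=1$, and always put $P_v=b_vz_v$. If $|P_v|<4$, then $v$ is a leaf of $\mathcal{R}$. Otherwise, both designated children $u$ of $v$ are added to $\mathcal{R}$, with
\[b_u=x_u(1-P_v),\qquad\kappa_u=\kappa_v(1-1/P_v).\]
The root is not a leaf, as $P_r=1-x$. Empty vertices have $P_v=0$, so $\mathcal{R}$ is finite. All $b_v$ and $\kappa_v$ are non-zero. Writing $|v|$ for the depth of $v$, we have
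\begin{equation}\label{eq:kappa}
|\kappa_v|\leq(5/4)^{|v|}.
\end{equation}
For $v\in\mathcal{R}$, define a M\"obius map $W_v$ and a set $\W_v$ by
\[W_v(z)=\frac1{\kappa_v}\cdot\frac{\xi}{1+\xi},\quad\text{where }\xi=b_v(z-z_v),\qquad\qquad\W_v=W_v(S).\]
The meaning of $W_v$ is that replacing $z_v$ by $z$ multiplies the value of the root by $1-W_v(z)$. We use four properties.

\medskip
\noindent(a) \emph{We have $x(1-\W_r)=\X$.} Indeed, $x(1-W_r(z))=1/(1+z)$.

\medskip
\noindent(b) \emph{If $u$ is a child of $v$ in $\mathcal{R}$, then $\W_u\subset\W_v$.} Replacing $z_u$ by $z\in S$ replaces $z_v$ by $z'=z_v(1+z_u)/(1+z)$, which lies in $S$. The corresponding quantities satisfy
\[\xi_v=\frac{P_v(z_u-z)}{1+z},\qquad1+\xi_v=\frac{(1+z_u)(1+\xi_u)}{1+z}.\]
Dividing one by the other gives $W_v(z')=W_u(z)$.

\medskip
\noindent(c) \emph{Let $u_1,u_2$ be the children of $v$ in $\mathcal{R}$, and put $q=1-1/P_v$. If $w_i\in\W_{u_i}$ and $|\kappa_vw_i|\leq1/4$ for $i=1,2$, then $\W_v$ contains}
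\[w_1*w_2:=\frac{w_1+w_2-(1+q)\kappa_vw_1w_2}{1-q\kappa_v^2w_1w_2},\qquad\text{\emph{and}}\qquad|w_1*w_2-w_1-w_2|\leq4|\kappa_vw_1w_2|.\]
On its own, the change at $u_i$ multiplies $z_v$ by $1+\xi_i/P_v$, where $\xi_i=\kappa_vw_i/(1-\kappa_vw_i)$. This factor is finite and non-zero. Making both changes multiplies $z_v$ by the product of the two factors, and gives a point of $S$ with $\xi=\xi_1+\xi_2+\xi_1\xi_2/P_v$. Substituting into $W_v$ gives the formula, and the bound follows from $|q|\leq5/4$.

\medskip
\noindent(d) \emph{There are constants $0<c_1\leq1\leq C_1$, depending only on $c_0$, such that for every leaf $u$ of $\mathcal{R}$ the set $\kappa_u\W_u\cap D(0,C_1)$ contains a closed disc of radius $c_1$.} Apply Lemma~\ref{lem:scales} with $\ell=1/|b_u|$. Then $\xi=b_uz-P_u$ covers a disc of radius $c_0$ inside $D(0,5)$. Pass to a subdisc of radius $c_0/4$ at distance at least $c_0/4$ from $-1$, and apply $\xi\mapsto\xi/(1+\xi)$.

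\medskip
Put $B=43C_1^2$ and $A=4B/c_1$. Note that $A\geq8C_1$ and $A\geq B/(2C_1)$. There are two cases.

\medskip
\noindent\textbf{Case I: some leaf $u$ has $|\kappa_u|\leq A$.}
By (b) and (d), the set $1-\W_r$ contains a disc of radius $\tau=c_1/|\kappa_u|\geq c_1/A$ inside $D(0,(A+C_1)\tau/c_1)$. This disc contains a disc of radius $\tau/2$ whose centre has modulus at least $\tau/2$. The lemma follows from (a).

\medskip
\noindent\textbf{Case II: every leaf $u$ has $|\kappa_u|>A$.}
Now each leaf has a small effect on the root, and we add up many such effects. Let $m(v)$ be the minimum of $|\kappa_u|$ over the leaves $u$ at or below $v$. This function is non-decreasing along downward paths. The inequality $m(v)\leq A2^{|v|}$ fails at the root, and it holds at every leaf by~\eqref{eq:kappa}. Let $\mathcal{A}$ consist of the first vertex satisfying it on each path from the root. Then
\[A2^{|a|-1}<m(a)\leq A2^{|a|}\qquad\text{for }a\in\mathcal{A}.\]
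For every $v$ at or above $\mathcal{A}$, Kraft's equality gives $\sum_a2^{-|a|}=2^{-|v|}$, where the sum is over the $a\in\mathcal{A}$ at or below $v$.

By (b) and (d), for each $a\in\mathcal{A}$ there is an affine function $w_a(s)$ of slope $c_12^{-|a|}/A$ such that
\[w_a(s)\in\W_a\qquad\text{and}\qquad|w_a(s)|\leq2C_12^{-|a|}/A\qquad\text{for }|s|\leq1.\]
For $v$ above $\mathcal{A}$, with children $u_1,u_2$, define $w_v(s)=w_{u_1}(s)*w_{u_2}(s)$. Let $L_v(s)$ be the sum of $w_a(s)$ over the $a\in\mathcal{A}$ at or below $v$, so that $|L_v(s)|\leq2C_12^{-|v|}/A$. We show by induction upwards that $w_v$ is holomorphic on the closed unit disc, takes values in $\W_v$, and satisfies
\begin{equation}\label{eq:linear}
|w_v(s)-L_v(s)|\leq B(5/16)^{|v|}/A^2.
\end{equation}
This is trivial on $\mathcal{A}$. Suppose that it holds at both children of $v$, and let $j=|v|$. Then $|w_{u_i}|\leq2C_12^{-j}/A$, so $|\kappa_vw_{u_i}|\leq1/4$ by~\eqref{eq:kappa}. Thus (c) applies, and
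\[|w_v-L_v|\leq\frac{2B(5/16)^{j+1}}{A^2}+4\Big(\frac54\Big)^j\frac{4C_1^24^{-j}}{A^2}=\Big(\frac{5B}8+16C_1^2\Big)\frac{(5/16)^j}{A^2}\leq\frac{B(5/16)^j}{A^2}.\]

At the root, $L_r(s)=L_r(0)+c_1s/A$ with $|L_r(0)|\leq1/4$, and the error in~\eqref{eq:linear} is at most $c_1/(4A)$. By Rouch\'e's theorem, $\W_r$ contains $D(L_r(0),c_1/(2A))$. The lemma again follows from (a).
\end{proof}

\subsection{Completing the proof}

Since $X$ is unbounded, Lemma~\ref{lem:fat} gives points $y_k\to\infty$ with $D(y_k,c|y_k|)\subset\X$. We may assume $c<1$. For $|t-1|<c$, the maps $g_{\lambda ty_k}\,g_{\lambda y_k}$ belong to $\Gamma$ and converge to
\[h_t:\ x\mapsto\frac{x}{x+t}.\]
So $h_t\in\Gamma$. In the coordinate $s=1/x$, this is the affine map $s\mapsto1+ts$.

Choose a root of unity $t_0\neq1$ with $|t_0-1|<c/2$. Then $h_{t_0}$ has finite order, so $\Gamma$ contains $h_{t_0}^{-1}h_t:s\mapsto(t/t_0)s$. Hence $\Gamma$ contains multiplication by every number in a neighbourhood of $1$, and therefore by every non-zero complex number. As $V$ is closed and contains a point other than $0$ and $\infty$, we conclude that $V=\Riem$.\qed

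\end{document}
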